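\documentclass[12pt]{amsart}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\E{\mathbb{E}}
\def\tE{\widetilde{\mathbb{E}}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\B{\mathbb{B}}
\def\cF{\mathcal{F}}
\def\cX{\mathcal{X}}
\def\eps{\varepsilon}
\def\vf{\varphi}
\def\dist{{\rm dist}}
\def\Var{{\rm Var}}
\def\Leb{{\rm Leb}}

\title{Front speed in stochastic advection.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a KPP reaction front stirred by a periodic incompressible random
flow with chaotic trajectories, such as a stationary solution of the
two-dimensional Navier--Stokes equations with nondegenerate white noise
forcing. Almost every fluid particle has zero asymptotic velocity. We prove
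that the speed of the front nevertheless stays bounded away from zero as the
molecular diffusivity $\kappa$ vanishes. For all $\kappa$ and all reaction
rates $r$ it is of order $\min(\sqrt r,1)+\sqrt{\kappa r}$. When $\kappa$
and $r$ tend to zero, at any relative rate, it obeys Damk\"ohler's eddy
diffusivity formula.
\end{abstract}
\maketitle

\section{Introduction.}

A chaotic system has many orbits which violate the law of large numbers.
They fill a set of measure zero and usually cannot be observed. This changes
when some mechanism multiplies matter exponentially fast, for then an
exponentially small part of the initial mass can decide the outcome.
A chemical reaction is such a mechanism. In this note we use the atypical
orbits of a random flow to determine how fast a flame moves when molecular
diffusion is very weak.

The temperature $\theta\in[0,1]$ of the fluid solves
\begin{equation}\label{KPP}
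\partial_t\theta+u_t\cdot\nabla\theta=\kappa\Delta\theta+rf(\theta),
\qquad x\in\R^N,\quad N\geq2 .
\end{equation}
Here $f\in C^1[0,1]$ is of KPP type: $f(0)=f(1)=0$, $f'(0)=1$ and
$0<f(s)\leq s$ on $(0,1)$. The velocity $u_t$ is a stationary Markov process
whose values are divergence free vector fields of zero mean on
$\T^N=\R^N/\Z^N$. Our assumptions on it are listed in Section \ref{asm}.
The main example is the stationary solution of the Navier--Stokes system
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u={\rm Re}^{-1}\Delta u-\nabla\Pi
+\sum_m q_m e_m\dot\beta_m,\qquad {\rm div}\,u=0
\end{equation}
on $\T^2$. The Reynolds number ${\rm Re}$ is arbitrary, the $\beta_m$ are
independent Brownian motions, and $\{e_m\}$ is the real Fourier basis of
divergence free fields of zero mean. We take $q_m\asymp|k_m|^{-\alpha}$,
where $k_m$ is the wave vector of $e_m$ and $\alpha>5$.

For fixed parameters the burnt region has a limit shape.

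\begin{theorem}[\cite{NX}]\label{ThNX}
Let $\kappa,r>0$. Let $\psi$ solve (\ref{KPP}) without the reaction term,
with $\psi(0,x)=e^{-\xi\cdot x}$. The limit
$\Lambda_\kappa(\xi)=\lim_{t\to\infty}t^{-1}\ln\psi(t,0)$ exists almost
surely and is a nonrandom convex function of $\xi\in\R^N$. Put
$$
\B=\{v:\ \xi\cdot v-\Lambda_\kappa(\xi)\leq r\ \text{ for all }\xi\}.
$$
If $\theta(0,\cdot)$ is nonzero and compactly supported, then almost surely
$\theta(t,tv)\to1$ for $v$ in the interior of $\B$, and $\theta(t,tv)\to0$
for $v\notin\B$.
\end{theorem}

The {\it front speed} in the direction of a unit vector $e$ is the support
function of this shape,
\begin{equation}\label{speed}
c(e;\kappa,r)=\max_{v\in\B}\,e\cdot v
=\inf_{s>0}\frac{r+\Lambda_\kappa(se)}{s}.
\end{equation}
The general lower bound of \cite{NX} is $c\geq2\sqrt{\kappa r}$, the speed in
a fluid at rest. It gives nothing in the limit $\kappa\to0$.

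This limit has been studied mostly for steady flows. Open channels give a
speed proportional to the amplitude of the flow \cite{CKOR,Z}, while closed
cells give a much smaller one \cite{NR}. In the plane the enhancement is tied
to the effective diffusivity \cite{RZ}. For time dependent flows with chaotic
trajectories, the computations of \cite{ZCX} indicate that the speed does not
vanish with $\kappa$. This is called a {\it residual front speed}.

An argument going back to Damk\"ohler \cite{Da} (see also \cite{ACVV})
predicts more: for a slow reaction one should replace $\kappa$ by the eddy
diffusivity in the formula $2\sqrt{\kappa r}$. For fixed $\kappa$ this is a
homogenization statement. However, a Lipschitz flow needs time at least of
order $|\ln\kappa|$ to bring a scalar to the diffusive scale, so
homogenization does not cover fixed $r$ and small $\kappa$. For the linear
equation, residual diffusivity has been proved for noisy Bernoulli maps
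\cite{CIN}, and mixing uniform in $\kappa$ has been proved for (\ref{NS})
in \cite{BBP3}. We know of no earlier proof of a residual front speed for
(\ref{NS}), nor of Damk\"ohler's formula uniformly in $\kappa$ for a smooth
chaotic flow.

In our setting almost every particle has zero asymptotic velocity, so
a residual speed has to come from exceptional particles. For flows which are
white in time such particles were found in \cite{CSS,SS}. Dolgopyat, Kaloshin
and Koralov showed that they are abundant.

\begin{theorem}[\cite{DKK2}]\label{ThDKK}
Consider a periodic incompressible flow with zero drift, driven by a
finite-dimensional Brownian motion and satisfying the hypoellipticity
conditions of \cite{DKK2}. Almost surely, the points with
$\liminf|x_t|/t>0$ form a set of Hausdorff dimension $N$.
\end{theorem}

We use the idea behind this theorem rather than its statement. A slight
preference for the particles which have just moved forward, repeated
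indefinitely, creates a drift at a small cost. We shall compute that cost for
flows correlated in time, uniformly in $\kappa$.

Let $\vf_t$ be the flow of $u_t$ on $\R^N$, and let
\begin{equation}\label{eddy}
D=\lim_{n\to\infty}\frac1{2n}\,\E\int_{\T^N}(\vf_nx-x)\otimes(\vf_nx-x)\,dx
\end{equation}
be its {\it eddy diffusivity}. It does not involve $\kappa$. We first prove
the following.

\begin{theorem}\label{ThExp}
Under assumptions (A)--(C) of Section \ref{asm},
$$
\Lambda_\kappa(\xi)=\xi\cdot D\xi+o(|\xi|^2)
\qquad\text{as }\ |\xi|+\kappa\to0 .
$$
\end{theorem}

In Section \ref{ScMain} we deduce from it our main result.

\begin{theorem}[{\bf Main Result}]\label{ThMain}
Suppose that assumptions (A)--(D) hold, as they do for (\ref{NS}). There is
a constant $C$ such that for all $\kappa>0$, $r>0$ and all unit vectors $e$
\begin{equation}\label{order}
C^{-1}\leq\frac{c(e;\kappa,r)}{\min(\sqrt r,1)+\sqrt{\kappa r}}\leq C .
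\end{equation}
In particular $\inf_{\kappa>0}c(e;\kappa,r)>0$ for every $r>0$. Moreover,
uniformly in $e$,
\begin{equation}\label{Dam}
\lim_{(\kappa,r)\to(0,0)}\frac{c(e;\kappa,r)}{2\sqrt{r\;e\cdot De}}=1 .
\end{equation}
\end{theorem}

By a change of time, (\ref{Dam}) also describes fast stirring. For fixed
$\kappa$ and $r$, the speed in the field $Au_{At}$ is asymptotic to
$2\sqrt{Ar\,e\cdot De}$ as $A\to\infty$.

There is a similar conclusion for the $G$-equation, in which the flame moves
relative to the fluid with a laminar speed $s_L\geq0$. The tip of the burnt
region then advances with the speed
$$
s_T(e)=\lim_{t\to\infty}t^{-1}\sup\,e\cdot(y_t-y_0),
$$
where the supremum is over all paths with $|\dot y_s-u_s(y_s)|\leq s_L$. By
the subadditive ergodic theorem the limit exists almost surely and in $L^1$,
and is not random.

\begin{corollary}\label{CrG}
Under assumptions (A)--(D) there is $C$ such that
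$C^{-1}(1+s_L)\leq s_T(e)\leq C(1+s_L)$ for all $s_L\geq0$ and all $e$.
\end{corollary}

For $s_L=0$ this says that the fastest particles of (\ref{NS}) are ballistic
in every direction. In steady cellular flows, by contrast, $s_T\to0$ as
$s_L\to0$ (see \cite{XY}).

\begin{remark}
The constants depend on the law of $u$, in particular on the Reynolds number.
We do not prove that $c(e;\kappa,r)$ converges as $\kappa\to0$ for fixed $r$,
and we do not treat ignition nonlinearities.
\end{remark}

\section{Nondegeneracy assumptions.}\label{asm}

Let $H$ be a separable Banach space, continuously embedded in the space of
$C^1$ divergence free fields of zero mean on $\T^N$. Throughout, $u_t$ is a
stationary ergodic Markov process in $H$ with continuous paths, $u_t(x)$ is
locally H\"older in $(t,x)$, and
\begin{equation}\label{mom}
\E\sup_{0\leq t\leq1}\|u_t\|_{C^1}^q<\infty\qquad\text{for all }q .
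\end{equation}
If $y$ is an independent uniform point of $\T^N$, then $u_t(\cdot+y)$ is
stationary and ergodic in space-time. Together with (\ref{mom}) for $q=2$,
this places us in the setting of Theorem \ref{ThNX}.

We write $\mu$ for the law of $u_0$, $\E_u$ for the expectation given
$u_0=u$, and $\cF_j$ for the $\sigma$-algebra generated by $u_t$, $t\leq j$.
Let $W$ be an independent Brownian motion in $\R^N$, and let $\E_W$ denote
averaging over $W$ alone. The equation
$$
dx_t=u_t(x_t)\,dt+\sqrt{2\kappa}\,dW_t
$$
defines volume preserving diffeomorphisms $\vf^\kappa_{s,t}$, which act both
on $\R^N$ and on $\T^N$. We omit $s$ when $s=0$, and $\kappa$ when
$\kappa=0$.

Conditions (A)--(C) below are required for $\mu$-almost every $u$.

(A) ({\it Lagrangian chaos}) There is a constant $\lambda_1>0$ such that for
every $x$ and every $v\neq0$, almost surely given $u_0=u$,
$$
\lim_{n\to\infty}n^{-1}\ln|d\vf_n(x)v|=\lambda_1 .
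$$

(B) ({\it mixing of the two-point motion}) For all $x\neq y$ in $\T^N$, the
law of $(u_n,\vf_nx,\vf_ny)$ given $u_0=u$ converges weakly to
$\mu\times\Leb\times\Leb$.

(C) ({\it loss of memory of the velocity}) There are $V\in L^1(\mu)$ and
constants $\gamma,\kappa_0>0$ such that for all $x$, $t\geq0$ and
$0\leq\kappa\leq\kappa_0$
$$
|\E_u\E_W\,u_t(\vf_t^\kappa x)|\leq V(u)e^{-\gamma t}.
$$

We shall see that (C) implies the existence of the limit (\ref{eddy}).

(D) ({\it nondegenerate dispersion}) The matrix $D$ is positive definite.

The Appendix verifies these conditions for (\ref{NS}).

It is convenient to express $\Lambda_\kappa$ through the flow. For
$\kappa\geq0$ put
$$
Z_t(\xi)=\int_{\T^N}\E_W\,e^{\xi\cdot(\vf_t^\kappa x-x)}\,dx .
$$
Let $\tE$ denote averaging over $W$ when $W_t=B_t+\sqrt{2\kappa}\,\xi t$
and $B$ is a standard Brownian motion. By the Cameron--Martin formula
\begin{equation}\label{CM}
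Z_t=e^{\kappa|\xi|^2t}\int_{\T^N}\tE\exp\Big(\xi\cdot\int_0^t
u_s(\vf_s^\kappa x)\,ds\Big)dx .
\end{equation}
Since $\int u_s(\vf_s^\kappa x)\,dx=0$, Jensen's inequality gives the first of
the bounds
\begin{equation}\label{crude}
\kappa|\xi|^2t\leq\ln Z_t\leq\kappa|\xi|^2t+|\xi|\int_0^t\|u_s\|_\infty ds .
\end{equation}

Now let $\kappa>0$. The function $w=e^{\xi\cdot x}\psi$ is periodic, has
integral $Z_t$ over $\T^N$, and solves
\begin{equation}\label{eqw}
\partial_tw+(u_t+2\kappa\xi)\cdot\nabla w
=\kappa\Delta w+(\kappa|\xi|^2+\xi\cdot u_t)w .
\end{equation}
The parabolic Harnack inequality gives
$\max w(t,\cdot)\leq C_t\min w(t+1,\cdot)$, where
$\ln C_t\leq C(\kappa,\xi)(1+\sup_{|s-t|\leq1}\|u_s\|_\infty^2)$. This is
$o(t)$ almost surely by (\ref{mom}). Hence $w(t,x)$ and $Z_t$ have the same
growth rate for every $x$. By (\ref{crude}) the sequence $n^{-1}\ln Z_n$ is
uniformly integrable, so
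\begin{equation}\label{LZ}
\Lambda_\kappa(\xi)=\lim_{n\to\infty}n^{-1}\E\ln Z_n(\xi).
\end{equation}

\section{Idea of the proof.}

\subsection{A model example}
This subsection is only motivation. Divide the line into unit cells. At each
step, stretch the left half of every cell onto its left neighbor and the right
half onto its right neighbor. A point chosen uniformly performs a simple
random walk.

The device of \cite{DKK2} is to discard, at every step, a small piece from the
rear of each stretched segment. The surviving points drift forward and form a
set of dimension close to one. We use a softer version, in which the two
halves receive the weights $(1\pm a)/2$. The weighted points have velocity
$a$, and for small $a$ their mass after $n$ steps is carried by a set of
Lebesgue measure about $e^{-na^2/2}$. The reaction multiplies this mass by
$e^{rn}$. So the front can keep up with these points if $a^2/2<r$, which
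suggests the speed $\sqrt{2r}$. Molecular diffusion does not enter this count.

\subsection{Passing from the model to the flow}
Three things need attention.

1. {\it There must be something to choose from.} Repeated weighting could
concentrate the measure on a set so small that all its points move together,
and then further weighting would gain nothing. In \cite{DKK2} this is
prevented by stopping each piece of a curve at a hyperbolic time, when it has
regained unit size. Diffusion destroys curves, so we measure size by an energy
integral instead. The Lyapunov exponent lowers the logarithm of the energy at
a definite rate, while the weights raise it at a rate $O(|\xi|)$.

2. {\it The velocity has memory.} Particles chosen for moving forward could
tend to move back later. A corrector removes this effect.

3. {\it Nothing may deteriorate as $\kappa\to0$.} We never use the smoothing
effect of diffusion. Apart from (C), every estimate compares $\vf^\kappa$
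with $\vf$ on a bounded time interval.

Several of the tools are borrowed. Negative powers of the distance were used
as Lyapunov functions in \cite{BS}, and energies of advected measures in
\cite{DKK1}. Lemma \ref{LmUE} is a version of an argument of Furstenberg and
Kifer \cite{FK}. The corrector is Gordin's; for a tracer in (\ref{NS}) see
\cite{KPS}. Writing $\ln Z_n$ as a martingale plus a sum over pairs of
particles is standard for directed polymers \cite{CH,CSY}.

Section \ref{ScExp} makes the expansion in (A) uniform. The weighted measures
are built in Section \ref{ScMes}, and Section \ref{ScEn} shows that they stay
spread out. Theorem \ref{ThExp} is proved in Section \ref{ScGain}, and
Theorem \ref{ThMain} in Section \ref{ScMain}.

\section{Control of expansion.}\label{ScExp}

Let $\cX$ be a compact metric space. Call a function $F(u,z)$ on $H\times\cX$
{\it admissible} if it is measurable in $u$, continuous in $z$, and
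$\sup_z|F(\cdot,z)|\in L^1(\mu)$. We use a standard compactness property (see
\cite[Section 1.5]{Ar}). Every sequence of probability measures on
$H\times\cX$ with first marginal $\mu$ has a subsequence which converges, on
all admissible functions, to a measure of the same kind.

We apply this to the action of $\vf_n$ on $\cX=\T^N\times S^{N-1}$ and on
$\cX=\T^N\times\T^N$. In both cases $(u_n,z_n)$ is a Markov chain. By
dominated convergence its transition operator $PF(u,z)=\E_uF(u_1,z_1)$
preserves admissible functions.

Put
$$
\ell_n(u)=\min_{x\in\T^N,\ |v|=1}\E_u\ln|d\vf_n(x)v| .
$$

\begin{lemma}\label{LmUE}
$\ell_n/n\to\lambda_1$ in $L^1(\mu)$.
\end{lemma}

\begin{proof}
We have $|\ln|d\vf_n(x)v||\leq\int_0^n\|\nabla u_t\|_\infty dt$ for $|v|=1$.
After division by $n$, the right side is bounded in $L^2$. So the convergence
in (A) also holds in $L^1$, for any initial law of $(u_0,x,v)$ with first
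marginal $\mu$.

Choose measurably a point $z_0=(x,v)$, depending on $u_0$ and $n$, at which
the minimum defining $\ell_n(u_0)$ is attained. Let $m_n$ be the average of the
laws of $(u_j,z_j)$ over $0\leq j<n$. The function
$F(u,z)=\E_u\ln|d\vf_1(x)v|$ is admissible, and the Markov property gives
$$
\frac1n\int\ell_n\,d\mu=\int F\,dm_n .
$$
For admissible $F'$ we have $\int(PF'-F')\,dm_n=O(1/n)$. Hence every limit
point $m$ of $m_n$ is stationary. For such $m$ and every $k$,
$$
\int F\,dm=\frac1k\int\E_u\ln|d\vf_k(x)v|\,dm ,
$$
and the right side tends to $\lambda_1$ as $k\to\infty$. Thus
$\int\ell_n/n\,d\mu\to\lambda_1$.

On the other hand, for a fixed pair $(x,v)$ we have
$\ell_n/n\leq n^{-1}\E_u\ln|d\vf_n(x)v|$, and the right side tends to
$\lambda_1$ in $L^1(\mu)$. So the positive part of $\ell_n/n-\lambda_1$ tends
to zero in $L^1(\mu)$. Since the integral tends to zero, so does the negative
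part.
\end{proof}

\section{Construction of the weighted measures.}\label{ScMes}

From now until Section \ref{ScMain} we assume $|\xi|\leq1$ and
$0\leq\kappa\leq\kappa_0$. Under $\tE$ the forcing
$\sqrt{2\kappa}\,W_t=\sqrt{2\kappa}\,B_t+2\kappa\xi t$ tends to zero with
$\kappa$. By Gronwall's inequality, for almost every $u$ and $B$,
\begin{equation}\label{conv}
\vf^\kappa_{j,t}\to\vf_{j,t}\quad\text{in }C^1\text{ as }\kappa\to0,
\end{equation}
uniformly in $|\xi|\leq1$ and in $t$ from a bounded interval.

\subsection{The corrector}
Define
$$
\chi_\kappa(u,x)=\int_0^\infty\E_u\E_W\,u_t(\vf^\kappa_tx)\,dt,\qquad
\bar\chi(u)=\int_0^\infty\min\{V(u)e^{-\gamma t},\,\E_u\|u_t\|_\infty\}\,dt .
$$
By (C) we have $|\chi_\kappa|\leq\bar\chi$. By dominated convergence
$\chi_\kappa(u,x)$ is continuous in $(\kappa,x)$, and its integral over $x$ is
zero. The inequality $\min(a,b)\leq a^{1/8}b^{7/8}$, H\"older's inequality and
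(\ref{mom}) show that the integrand of $\bar\chi$ has $L^4(\mu)$ norm
$O(e^{-\gamma t/8})$. Hence $\bar\chi\in L^4(\mu)$.

The corrected displacement during the $j$-th unit of time is
$$
M_j^\kappa(x)=\int_j^{j+1}u_t(\vf^\kappa_{j,t}x)\,dt
+\chi_\kappa(u_{j+1},\vf^\kappa_{j,j+1}x)-\chi_\kappa(u_j,x).
$$
We write $M_j=M_j^0$.

\begin{lemma}\label{LmM}
Let $A_j=\int_j^{j+1}\|u_t\|_\infty dt+\bar\chi(u_j)+\bar\chi(u_{j+1})$.
This is a stationary sequence in $L^4$ which does not depend on $W$, $\xi$ or
$\kappa$. Furthermore:

\noindent (a) $|M_j^\kappa(x)|\leq A_j$ and
$\E(\E_WM_j^\kappa(x)\,|\,\cF_j)=0$;

\noindent (b) $\int M_j\,dx=0$, the limit (\ref{eddy}) exists, and
$2D=\E\int M_0\otimes M_0\,dx$;

\noindent (c) $\E\big[A_j\,\tE\sup_x|M_j^\kappa(x)-M_j(x)|\big]\to0$ as
$\kappa\to0$, uniformly in $j$ and $\xi$.
\end{lemma}

\begin{proof}
Part (a) follows from the definition of $\chi_\kappa$ and the Markov property.
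The first claim in (b) holds because the flow preserves volume and both $u_t$
and $\chi_0$ have zero mean. Next,
$$
\vf_nx-x=\sum_{j<n}M_j(\vf_jx)+\chi_0(u_0,x)-\chi_0(u_n,\vf_nx).
$$
The terms of the sum are martingale differences. After integration over $x$
they all have the same second moment, and the last two terms are bounded in
$L^2$. This proves (b). Part (c) follows from (\ref{conv}), the continuity of
$\chi_\kappa$, dominated convergence and stationarity.
\end{proof}

\subsection{The measures}
Let $\rho_0$ be the Lebesgue measure on $\T^N$. Given $\rho_j$, put
$$
z_j=\int\tE\,e^{\xi\cdot M_j^\kappa(x)}\,d\rho_j(x),\qquad
\int g\,d\rho_{j+1}=\frac1{z_j}\int\tE\Big[e^{\xi\cdot M_j^\kappa(x)}
g(\vf^\kappa_{j,j+1}x)\Big]d\rho_j(x).
$$
Thus $\rho_j$ is an $\cF_j$-measurable probability measure. The increments of
$W$ are independent, so
$$
z_0\cdots z_{n-1}=\int\tE\exp\Big(\xi\cdot\sum_{j<n}
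M_j^\kappa(\vf_j^\kappa x)\Big)dx .
$$
The correctors telescope, and comparison with (\ref{CM}) gives
\begin{equation}\label{tele}
\Big|\ln Z_n-\kappa|\xi|^2n-\sum_{j<n}\ln z_j\Big|
\leq\bar\chi(u_0)+\bar\chi(u_n).
\end{equation}
In the same way, for $T\geq1$ and $a=A_j+\dots+A_{j+T-1}$,
\begin{equation}\label{compare}
e^{-2|\xi|a}\;\tE\,(\vf^\kappa_{j,j+T})_*\rho_j\ \leq\ \rho_{j+T}\ \leq\
e^{2|\xi|a}\;\tE\,(\vf^\kappa_{j,j+T})_*\rho_j .
\end{equation}
The statistics of two weighted particles are recorded by the measures $\nu_n$
on $H\times\T^N\times\T^N$ given by
$$
\int F\,d\nu_n=\frac1n\sum_{j<n}\E\iint F(u_j,x,y)\,d\rho_j(x)\,d\rho_j(y).
$$
They depend on $\xi$ and $\kappa$, and their first marginal is $\mu$.

\section{Energy of the weighted measures.}\label{ScEn}

Embed $\T^N$ in $\R^{2N}$ as a product of circles of length one, and let
$\varrho$ be the Euclidean distance between the images. Then
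$\frac2\pi\dist\leq\varrho\leq\dist$, and $\varrho/\dist\to1$ near the
diagonal. For $0<p<1$ let
$$
I_p(\rho)=\iint\varrho(x,y)^{-p}\,d\rho(x)\,d\rho(y).
$$
The Riesz kernel is positive definite. Hence the energy of an average of
measures is at most the average of their energies. Note that
$I_p(\rho_0)<\infty$.

\begin{lemma}\label{LmEn}
For every $\eps>0$ there are $\delta',\eps'>0$ such that if
$|\xi|+\kappa\leq\eps'$, then
$$
\limsup_{n\to\infty}\nu_n\{\varrho(x,y)<\delta'\}\leq\eps .
$$
\end{lemma}

\begin{proof}
We shall choose an integer $T$ and positive numbers $p<1$, $\delta$, $R$, $K$
below. Put $L_j=\ln I_p(\rho_j)$, $a_j=A_j+\dots+A_{j+T-1}$ and
$$
Y_j(x,y)=\ln\frac{\varrho(\vf^\kappa_{j,j+T}x,\,\vf^\kappa_{j,j+T}y)}
{\varrho(x,y)},\qquad
G_j=1+\int_j^{j+T}\|\nabla u_t\|_\infty\,dt .
$$
Then $|Y_j|\leq G_j$, and $G_j$ does not depend on $W$.

{\it Step 1: one block of time.}
Let $\pi_j$ be the probability measure proportional to
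$\varrho^{-p}\,d\rho_j\,d\rho_j$. By (\ref{compare}) and the convexity of the
energy,
$$
I_p(\rho_{j+T})\leq e^{4|\xi|a_j}\,\tE\,I_p\big((\vf^\kappa_{j,j+T})_*\rho_j\big)
=e^{4|\xi|a_j}\,I_p(\rho_j)\int\tE\,e^{-pY_j}\,d\pi_j .
$$
The same bound for fewer steps shows that every $L_j$ is finite and has an
integrable positive part. Hoeffding's lemma states that
$\ln\E e^{X}\leq\E X+b^2/2$ if $|X|\leq b$. Applying it for a fixed velocity
path we get
\begin{equation}\label{step}
L_{j+T}\leq L_j+\Delta_j,\qquad
\Delta_j=-p\int\tE\,Y_j\,d\pi_j+\frac{p^2G_j^2}{2}+4|\xi|a_j .
\end{equation}
Here $|\Delta_j|\leq Q_j:=G_j+G_j^2+4a_j$. The sequence $Q_j$ is stationary,
square integrable, and does not depend on $\xi$ or $\kappa$.

{\it Step 2: a large energy tends to decrease.}
For nearby points $x\neq y$ let $v_{xy}$ be the unit vector pointing from $x$
to $y$. Put
$$
h_j=\tE\sup_{0<\varrho(x,y)\leq\delta}
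\big|Y_j(x,y)-\ln|d\vf_{j,j+T}(x)v_{xy}|\big|\ \leq\ 2G_j .
$$
By (\ref{conv}) and dominated convergence, $\E h_j\to0$ as
$(\delta,\kappa)\to0$, uniformly in $\xi$ and $j$. If
$\varrho(x,y)\leq\delta$, the Markov property gives
$$
\E(\tE Y_j(x,y)\,|\,\cF_j)\geq\ell_T(u_j)-\E(h_j\,|\,\cF_j).
$$
For all other pairs the left side is at least
$\ell_T(u_j)-2\E(G_j\,|\,\cF_j)$. The $\pi_j$-measure of those pairs is at
most $\delta^{-p}e^{-L_j}$. Since $\pi_j$ is $\cF_j$-measurable, on the event
$\{L_j\geq R\}$ we obtain
\begin{equation}\label{drift}
\E(\Delta_j\,|\,\cF_j)\leq-pT\lambda_1+pT\zeta_j ,
\end{equation}
where
$$
\zeta_j=\Big|\lambda_1-\frac{\ell_T(u_j)}{T}\Big|
+\frac1T\,\E\Big(\frac{pG_j^2}{2}+h_j+2\delta^{-p}e^{-R}G_j
+\frac{4|\xi|a_j}{p}\ \Big|\ \cF_j\Big).
$$

Let $\eps_1>0$. We make the five terms of $\zeta_j$ small in turn. Choose $T$
by Lemma \ref{LmUE}, then $p$, then $\delta$ together with a bound on
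$\kappa$, then $R$, and finally a bound on $|\xi|$. This yields $\eps'>0$ such
that $\E\zeta_j\leq\eps_1$ for all $j$ whenever $|\xi|+\kappa\leq\eps'$.

{\it Step 3: a large energy is rare.}
Take $K$ with $\E Q_0^2/(2K)\leq pT\eps_1$. Let $\Psi$ be the function which
vanishes on $(-\infty,R]$ and has $\Psi'(s)=\min\{1,(s-R)/K\}$ for $s\geq R$.
It is nondecreasing, and $\Psi'$ is $1/K$-Lipschitz. By (\ref{step}),
$$
\Psi(L_{j+T})\leq\Psi(L_j)+\Psi'(L_j)\Delta_j+\frac{Q_j^2}{2K}.
$$
The factor $\Psi'(L_j)$ is $\cF_j$-measurable, lies in $[0,1]$, and vanishes
unless $L_j\geq R$. So (\ref{drift}) gives
$$
\E\Psi(L_{j+T})-\E\Psi(L_j)\leq-pT\lambda_1\,\P\{L_j\geq R+K\}+2pT\eps_1 .
$$
Sum over $j<n$. The sum of the left sides is at least
$-\sum_{j<T}\E\Psi(L_j)$, which is finite and independent of $n$. Therefore
$$
\limsup_{n\to\infty}\frac1n\sum_{j<n}\P\{L_j\geq R+K\}
\leq\frac{2\eps_1}{\lambda_1}.
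$$
If $L_j<R+K$, then
$(\rho_j\times\rho_j)\{\varrho<\delta'\}\leq(\delta')^pe^{R+K}$. It remains to
take $\eps_1=\lambda_1\eps/4$ and then $\delta'$ with
$(\delta')^pe^{R+K}\leq\eps/2$.
\end{proof}

Now that the diagonal is excluded, the mixing of the two-point motion
identifies the limit of $\nu_n$.

\begin{lemma}\label{LmEq}
For every admissible function $F$ on $H\times\T^N\times\T^N$,
$$
\lim_{(\xi,\kappa)\to0}\ \limsup_{n\to\infty}\
\Big|\int F\,d\nu_n-\int F\,d\mu\,dx\,dy\Big|=0 .
$$
\end{lemma}

\begin{proof}
Let $(\xi_i,\kappa_i)\to0$. For each $i$ let $\nu^i$ be any limit point of the
corresponding sequence $\nu_n$, and let $\nu$ be any limit point of $\nu^i$.
By compactness it is enough to show that $\nu=\mu\times\Leb\times\Leb$.

The sets $\{\varrho<\delta'\}$ are open, so the bound of Lemma \ref{LmEn}
passes to both limits. Hence $\nu$ gives zero mass to the diagonal.

Let $F'$ be admissible with $|F'|\leq1$. By (\ref{compare}) with $T=1$, the
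quantities
$$
\E\iint F'(u_{j+1},x,y)\,d\rho_{j+1}\,d\rho_{j+1}
\quad\text{and}\quad
\E\iint PF'(u_j,x,y)\,d\rho_j\,d\rho_j
$$
differ by at most
$$
\E\min\{2,e^{4|\xi|A_0}-1\}
+\E\,\tE\,\tE'\sup_{x,y}\big|F'(u_1,\vf_1^\kappa x,\hat\vf_1^\kappa y)
-F'(u_1,\vf_1x,\vf_1y)\big| .
$$
Here $\hat\vf^\kappa$ is driven by an independent copy of $W$, over which
$\tE'$ averages. This bound does not depend on $j$, and it tends to zero with
$(\xi,\kappa)$ by (\ref{conv}). Averaging over $j$ and passing to the limits
we get $\int PF'\,d\nu=\int F'\,d\nu$.

Thus $\int F'\,d\nu=\int P^nF'\,d\nu$ for all $n$. If $F'$ is continuous, then
by (B) the function $P^nF'$ converges to $\int F'\,d\mu\,dx\,dy$ at
$\nu$-almost every point. The lemma follows by bounded convergence.
\end{proof}

\section{Growth rate of the weighted mass.}\label{ScGain}

We prove the following statement, which includes $\kappa=0$. By (\ref{LZ}) it
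implies Theorem \ref{ThExp}.

\begin{lemma}\label{LmGain}
For every $\eps>0$ there is $\eps'>0$ such that if $|\xi|+\kappa\leq\eps'$,
then
$$
\limsup_{n\to\infty}\big|n^{-1}\E\ln Z_n(\xi)-\xi\cdot D\xi\big|
\leq\eps|\xi|^2 .
$$
\end{lemma}

\begin{proof}
If $|X|\leq b$, the third derivative of $s\mapsto\ln\E e^{sX}$ is bounded by
$2b^3$. Hence
$$
\big|\ln\E e^X-\E X-\tfrac12\Var X\big|\leq b^3 .
$$
Fix the velocity path and apply this to $X=\xi\cdot M_j^\kappa(x)$, where $x$
has law $\rho_j$ and $W$ is distributed as under $\tE$. We get
\begin{equation}\label{Taylor}
\Big|\ln z_j-\xi\cdot\int\tE M_j^\kappa\,d\rho_j-\frac12\Var X\Big|
\leq|\xi|^3A_j^3 .
\end{equation}

Consider the linear term. On a unit time interval, the two laws of the
increments of $W$ have relative entropy $\kappa|\xi|^2$. By Pinsker's
inequality
$$
|\tE M_j^\kappa-\E_WM_j^\kappa|\leq\sqrt{2\kappa}\,|\xi|A_j .
$$
Since $\rho_j$ is $\cF_j$-measurable, Lemma \ref{LmM}(a) gives
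$\E\int\E_WM_j^\kappa\,d\rho_j=0$. So the expectation of the linear term is
$O(\sqrt\kappa\,|\xi|^2)$.

Next, $\Var X$ differs from the variance of $\xi\cdot M_j$ with respect to
$\rho_j$ by at most $4|\xi|^2A_j\,\tE\sup_x|M_j^\kappa-M_j|$. By Lemma
\ref{LmM}(c), the expectation of this error is $o(|\xi|^2)$ as $\kappa\to0$.
The variance with respect to $\rho_j$ is an integral over pairs:
$$
\E\,\Var_{\rho_j}(\xi\cdot M_j)
=\E\iint\xi\cdot\Phi(u_j,x,y)\xi\;d\rho_j(x)\,d\rho_j(y),
$$
where
$$
\Phi(u,x,y)=\tfrac12\,\E_u\big[(M_0(x)-M_0(y))\otimes(M_0(x)-M_0(y))\big].
$$

All these estimates are uniform in $j$. Summing (\ref{Taylor}) and using
(\ref{tele}) we obtain
$$
\frac1n\,\E\ln Z_n=\frac12\,\xi\cdot\Big(\int\Phi\,d\nu_n\Big)\xi
+o(|\xi|^2)+O(1/n),
$$
where $o(|\xi|^2)$ refers to $|\xi|+\kappa\to0$ and is uniform in $n$. The
entries of $\Phi$ are admissible, and $\int\Phi\,d\mu\,dx\,dy=2D$ by Lemma
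\ref{LmM}(b). Lemma \ref{LmEq} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{ThMain}.}\label{ScMain}

By Theorem \ref{ThExp} and (D) there are $a,s_1,\kappa_1>0$ such that
\begin{equation}\label{quad}
as^2\leq\Lambda_\kappa(se)\leq a^{-1}s^2
\qquad\text{for } s\leq s_1,\ \kappa\leq\kappa_1,\ |e|=1 .
\end{equation}
Since $\Lambda_\kappa$ is convex and $\Lambda_\kappa(0)=0$, the ratio
$\Lambda_\kappa(se)/s$ is nondecreasing in $s$.

{\it The lower bound.} For $\kappa\leq\kappa_1$, consider separately
$s\leq s_1$ and $s\geq s_1$ in (\ref{speed}). This gives
$c\geq\min\{2\sqrt{ar},\,as_1\}$. For every $\kappa$, (\ref{crude}) gives
$\Lambda_\kappa(se)\geq\kappa s^2$ and so $c\geq2\sqrt{\kappa r}$. When
$\kappa\geq\kappa_1$ the last quantity is also at least
$2\sqrt{\kappa_1}\min(\sqrt r,1)$. This proves the lower bound in
(\ref{order}).

{\it The upper bound.} By (\ref{crude}),
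$c\leq2\sqrt{\kappa r}+\E\|u_0\|_\infty$, which suffices for $r\geq s_1^2$.
If $r\leq s_1^2$ and $\kappa\leq\kappa_1$, take $s=\sqrt r$ in (\ref{speed})
and use (\ref{quad}) to get $c\leq(1+a^{-1})\sqrt r$.

Now let $\kappa\geq\kappa_1$. Since $u_t$ has zero mean, the $L^1$ Poincar\'e
inequality applied to $w^2$ gives
$$
\int(\xi\cdot u_t)w^2\,dx
\leq C|\xi|\,\|u_t\|_\infty\|w\|_2\|\nabla w\|_2
\leq\kappa\|\nabla w\|_2^2+\frac{C^2|\xi|^2\|u_t\|_\infty^2}{4\kappa}\|w\|_2^2 .
$$
Multiply (\ref{eqw}) by $w$ and integrate. As $Z_t\leq\|w(t,\cdot)\|_2$, we
find
$$
\Lambda_\kappa(\xi)\leq\Big(\kappa+\frac{C^2\,\E\|u_0\|_\infty^2}{4\kappa}\Big)
|\xi|^2\leq C'\kappa|\xi|^2 .
$$
Hence $c\leq2\sqrt{C'\kappa r}$, and (\ref{order}) is proved.

{\it The asymptotics.} Write $D_e=e\cdot De$ and fix $\eps\in(0,1)$. By
Theorem \ref{ThExp} there is $s_2>0$ such that
$|\Lambda_\kappa(se)-D_es^2|\leq\eps D_es^2$ for $s\leq s_2$, all small
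$\kappa$ and all $e$. For small $r$, the choice $s=\sqrt{r/D_e}$ in
(\ref{speed}) gives $c\leq(2+\eps)\sqrt{rD_e}$. Considering $s\leq s_2$ and
$s\geq s_2$ separately gives
$$
c\geq\min\big\{2\sqrt{(1-\eps)rD_e},\ (1-\eps)D_es_2\big\}.
$$
For small $r$ the minimum equals its first term. This proves (\ref{Dam}). \qed

\medskip
{\it Proof of Corollary \ref{CrG}.} Clearly $s_T\leq s_L+\E\|u_0\|_\infty$.
The flow of $u_t+s_Le$ preserves volume, so its mean displacement at time $t$
is $s_Lte$. Hence $s_T\geq s_L$. Finally, the trajectories of $u_t$ are among
the allowed paths, and for $\kappa=0$
$$
\max_x\,e\cdot(\vf_nx-x)\geq s^{-1}\ln Z_n(se).
$$
By Lemma \ref{LmGain} and (D), a small fixed $s$ gives a positive lower bound
for $s_T(e)$ which does not depend on $s_L$ or $e$. \qed

\begin{remark}
The residual speed itself needs (C) only at $\kappa=0$. Indeed, use $\chi_0$
in the definition of $M_j^\kappa$ for all $\kappa$. Section \ref{ScEn} is not
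affected. The expectation of the linear term in (\ref{Taylor}) is now at most
$|\xi|\,\E\,\tE\sup_x|M_j^\kappa-M_j|$, which is $|\xi|\,o(1)$ as
$\kappa\to0$. The lower bound in (\ref{quad}) becomes $as^2-s\,o(1)$, and we
still obtain $\liminf_{\kappa\to0}c\geq\min\{2\sqrt{ar},\,as_1\}$.
\end{remark}

\appendix
\section{The Navier--Stokes system.}

For (\ref{NS}) let $H$ be the space of divergence free fields of zero mean in
the Sobolev space $H^\sigma(\T^2)$, where $\alpha-2<\sigma<\alpha-1$. The
equation defines a Markov process in $H$ with a unique stationary measure
$\mu$. The stationary solution has the regularity and the moments required in
Section \ref{asm}, and $0$ belongs to the support of $\mu$ (see
\cite{KS,BBP1}).

We use two results of Bedrossian, Blumenthal and Punshon-Smith. The first is
their theorem on Lagrangian chaos \cite{BBP1}. It states that (A) holds for
every $u$ in the support of $\mu$.

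The second is the geometric ergodicity of the two-point motion, proved in
\cite{BBP2} for $\kappa=0$ and in \cite{BBP3} uniformly for small $\kappa$.
There are positive constants $C,\gamma,p,\kappa_0$ and a $\mu$-integrable
function of the form
$$
V_0(u)=(1+\|u\|_H^2)^{b}\exp\big(\eta\|{\rm curl}\,u\|_{L^2}^2\big)
$$
with the following property. If $F(u,x,y)$ is continuous and
$|F|\leq1+\|u\|_H$, then for $x\neq y$, $t\geq0$ and
$0\leq\kappa\leq\kappa_0$
$$
\Big|\E_u\E_WF(u_t,\vf_t^\kappa x,\vf_t^\kappa y)-\int F\,d\mu\,dx\,dy\Big|
\leq\frac{C\,V_0(u)}{\dist(x,y)^{p}}\,e^{-\gamma t}.
$$
With $\kappa=0$ this gives (B). Taking for $F$ the components of $u(x)$, and
$y=x+(\frac12,\frac12)$, we get (C) with $V$ a constant multiple of $V_0$. In
particular $\bar\chi\leq V/\gamma$ is bounded on bounded subsets of $H$.

\begin{lemma}
The system (\ref{NS}) satisfies (D).
\end{lemma}

\begin{proof}
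Suppose that $e\cdot De=0$ for a unit vector $e=(e^1,e^2)$. Interchanging the
coordinates if necessary, we may assume $e^1\neq0$. By Lemma \ref{LmM}(b) and
the continuity of $M_0$, almost surely $e\cdot M_0(x)=0$ for all $x$.
Therefore, almost surely,
\begin{equation}\label{bdd}
\sup_x|e\cdot(\vf_1x-x)|\leq\bar\chi(u_0)+\bar\chi(u_1).
\end{equation}

Let $g$ be a smooth function on $[0,1]$ with $g(0)=g(1)=0$, and consider the
shear flow $\bar u_t(x)=g(t)(\sin2\pi x^2,\,0)$, where $x=(x^1,x^2)$. Its
nonlinear term vanishes. So it solves (\ref{NS}) with the noise replaced by a
smooth force acting on a single Fourier mode, and this force belongs to the
Cameron--Martin space of the noise. The solution of (\ref{NS}) depends
continuously, in $C([0,1];H)$, on the initial condition and on the stochastic
convolution. These two are independent, and $0$ is in the support of $\mu$.
Hence every neighborhood of $\bar u$ in $C([0,1];H)$ contains the stationary
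solution with positive probability.

The flow of $\bar u$ displaces the point $(0,\frac14)$ by $(\int g\,dt,\,0)$.
On a small enough neighborhood of $\bar u$, the left side of (\ref{bdd}) is
therefore at least $|e^1\int g\,dt|-1$, while $\|u_0\|_H\leq1$ and
$\|u_1\|_H\leq1$. The right side of (\ref{bdd}) is then bounded by a constant
which does not depend on $g$. Taking $\int g\,dt$ large we reach
a contradiction.
\end{proof}

\end{document}
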